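# Optimal Sparsification of Log-Concave Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any log-concave random vector in $\mathbb R^n$ and let $T\subseteq\mathbb R^n$ be bounded. We show that $\sup_{t\in T}X\cdot t$ is approximated by the maximum of $\exp(O(1/\varepsilon^2))$ shifted members of the process, with $L^2$ error at most $\varepsilon$ times the expected supremum of the centered process. With $\exp(O(\log(1/\delta)/\varepsilon^2))$ members, the same accuracy holds with probability $1-\delta$. The constants are universal and both bounds are optimal. This extends the Gaussian theorems of De, Nadimpalli, O'Donnell, and Servedio and of Nadimpalli to all log-concave measures.

The proof rests on a variance inequality for entropic optimal transport. For a log-concave source, the entropic potential at regularization $\tau$ is within $\min\{\sqrt{\tau W},\tau\sqrt n\}$ of the Brenier potential in $L^2$, up to an additive constant. Here $W$ is the optimal correlation, and no regularity of the transport map is assumed. We also obtain a junta theorem for norms and a polyhedral approximation theorem under log-concave measures.

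## 1 Introduction

The supremum of a Gaussian process can be reproduced, to any fixed relative accuracy, from a bounded number of its members. We show that log-concavity of the underlying measure is enough for this, with no loss in the bound.

**Suprema of Log-Concave Processes.** A random vector $X$ is *log-concave* if, on the affine hull of its support, it has a density $e^{-U}$ with $U$ convex and possibly infinite. Examples include Gaussian vectors, vectors with independent exponential coordinates, and uniform points in convex bodies. Given a nonempty bounded set $T\subseteq\mathbb R^n$ and bounded *drifts* $(m_t)_{t\in T}$, write
$$
f(x):=\sup_{t\in T}\{x\cdot t+m_t\},\qquad w_X(T):=\mathbb E\sup_{t\in T}\,(X-\mathbb EX)\cdot t .
$$
For standard Gaussian $X$, the *width* $w_X(T)$ is the usual Gaussian width. A *sparsifier* of $f$ of size $|S|$ is a function
$$
h(x)=\max_{s\in S}\{x\cdot s+m_s+c_s\},\qquad S\subseteq T,\quad c_s\ge0 .
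$$

**Sparsification in Gaussian Space.** Suppose $X$ is standard Gaussian and $m\equiv0$. De, Nadimpalli, O'Donnell, and Servedio [DNOS26] constructed sparsifiers of size $\exp\exp(O(1/\varepsilon))$ with $L^1$ error $\varepsilon\, w_X(T)$. Nadimpalli [Nad26] reduced the size to $\exp(O(1/\varepsilon^2))$, obtained the error bound in $L^2$, and proved a matching lower bound.

Both proofs cluster $T$ in the Euclidean metric and then apply Gaussian concentration or its strongly log-concave extension. Neither step is available for a general log-concave vector. To our knowledge, no dimension-free bound of any size was known in that setting.

**This Work: All Log-Concave Measures.** Throughout, $C$, $c$, and the constants in $O(\cdot)$ are universal.

**Theorem 1.** *Let $X$ be log-concave and $0<\varepsilon<1$. Every $f$ as above has a sparsifier $h$ of size at most $\exp(C/\varepsilon^2)$ with*
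$$
\|f(X)-h(X)\|_{L^2}\le\varepsilon\, w_X(T).
$$

**Theorem 2.** *Let $X$ be log-concave and $0<\varepsilon,\delta<1/2$. Every $f$ as above has a sparsifier $h$ of size at most $\exp(C\log(1/\delta)/\varepsilon^2)$ with*
$$
\Pr\big[\,|f(X)-h(X)|>\varepsilon\, w_X(T)\,\big]\le\delta .
$$

Theorem 1 is optimal by [Nad26, Theorem 2], and Proposition 15 shows that Theorem 2 is optimal as well.

Proposition 16 shows that log-concavity cannot be replaced by two natural alternatives. Dimension-free sparsification fails for a subgaussian vector whose widths are a fixed multiple of the Gaussian ones. It also fails in every class of Borell's hierarchy of convex measures that is larger than the log-concave class. The case of Rademacher vectors is not covered by our method, and we leave it open.

### 1.1 Applications

#### 1.1.1 Convergence of Entropic Potentials

Let $\mu$ be a centered log-concave measure with a density, and let $\rho$ be another probability measure on $\mathbb R^n$. For $\tau\ge0$, let $\pi_\tau$ maximize
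$$
\int x\cdot t\,d\pi-\tau\,\mathrm{KL}(\pi\,\|\,\mu\otimes\rho)
$$
over couplings of $\mu$ and $\rho$, and put $W(\tau):=\int x\cdot t\,d\pi_\tau$. The plan $\pi_0$ is induced by the gradient of the convex *Brenier potential* $\varphi_0$. For $\tau>0$, the density of $\pi_\tau$ with respect to $\mu\otimes\rho$ has the form $\exp((x\cdot t-\varphi_\tau(x)-\psi_\tau(t))/\tau)$, and $\varphi_\tau$ is the *entropic potential*.

**Theorem 3.** *Suppose that $\rho$ is finitely supported, or that $\mu$ and $\rho$ are both compactly supported. Then for every $\tau>0$,*
$$
\operatorname{Var}_\mu[\varphi_\tau-\varphi_0]\ \le\ \tau\,\big(W(0)-W(\tau)\big)\ \le\ \min\{\tau W(0),\ n\tau^2\}.
$$

The bounds do not involve the diameters of the supports, the number or weights of the atoms of $\rho$, or the smoothness of $\varphi_0$. The example in Section 1.2.2 attains both up to a constant factor.

#### 1.1.2 A Junta Theorem for Norms

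A *$k$-junta norm* is a seminorm on $\mathbb R^n$ that factors through a linear map of rank at most $k$. The next result gives the bound of [Nad26, Theorem 3] with any symmetric log-concave measure in place of the Gaussian.

**Theorem 4.** *Let $X$ be symmetric and log-concave, let $q$ be a norm, and let $0<\varepsilon<1/2$. There is a $k$-junta norm $\phi$ with $k\le\exp(O(\log(1/\varepsilon)/\varepsilon^4))$ such that*
$$
\Pr\big[(1-\varepsilon)q(X)\le\phi(X)\le(1+\varepsilon)q(X)\big]\ge1-\varepsilon .
$$

#### 1.1.3 Polyhedral Approximation of Convex Sets

**Corollary 5.** *Let $\mu$ be log-concave, let $K$ be an origin-symmetric convex body with $\mu(K)\ge2/3$, and let $0<\varepsilon,\delta<1/2$. There is an intersection $P$ of $\exp(O(\log(1/\delta)/\varepsilon^2))$ halfspaces with*
$$
\mu\big((1-\varepsilon)K\setminus P\big)+\mu\big(P\setminus(1+\varepsilon)K\big)\le\delta .
$$

### 1.2 Technical Overview

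In this overview $X$ is centered and $w_X(T)=1$.

#### 1.2.1 The [Nad26] Approach

Nadimpalli takes an $\varepsilon$-net of $T$, which is small by Sudakov's minoration. He slides each index to its net point while adjusting the shifts. The error is controlled because conditioning a Gaussian on a convex set does not increase the variance of a linear function.

Both facts fail in our setting. If $X$ is uniform on $[-1,1]^n$, then $\{e_1,\dots,e_n\}$ has width at most $1$ and no small net. Conditioning the same $X$ on a thin tube around the main diagonal multiplies the variance in that direction by a factor of order $n$.

#### 1.2.2 A Guiding Example

Let $X$ be uniform on $[-1,1]^n$ and $T=\{\pm1/n\}^n$, so that $f(x)=\|x\|_1/n$ and the width is $1/2$. The softmax at temperature $\tau$ satisfies
$$
\tau\log\sum_{t\in T}e^{x\cdot t/\tau}-f(x)=\tau\sum_{i=1}^n\log\big(1+e^{-2|x_i|/(n\tau)}\big).
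$$
At $\tau=1/n$ this difference has mean of order $1$, but its variance is only of order $1/n=\tau=n\tau^2$. So a softmax can be far from the maximum and still approximate it well after a shift.

#### 1.2.3 Our Approach

We keep the indices fixed and raise the temperature from $0$ to $\tau\asymp\varepsilon^2$. Along the way we adjust the shifts so that each index keeps its probability of being selected. The resulting softmax functions are the entropic potentials $\varphi_\tau$.

The softmax is jointly convex in the point, the shifts, and the temperature, so Prékopa's theorem applies to it. We deduce that
$$
\operatorname{Var}[\partial_\tau\varphi_\tau(X)]\le-W'(\tau).
$$
Since $W$ takes values in $[0,1]$, the path has $L^2$ length at most $\sqrt\tau$ modulo constants.

A second use of Prékopa's theorem shows that the index selected at temperature $\tau$ carries $O(1/\tau)$ bits of information about $X$, with an exponential tail. This takes the place of Sudakov's minoration. Gumbel noise then turns the softmax into a true maximum, and only $\exp(O(1/\tau))$ of the perturbed indices need to be kept.

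For Theorem 2 we choose the shifts differently. A fixed-point argument balances the region where the softmax is too large against the region where it is too small.

### 1.3 Related Work

**Log-Concave Processes.** Zhang [Zha26] recently proved Latała's conjecture on weak and strong moments. His Proposition 2.2 uses displacement convexity to compare the best payoffs achievable under mutual-information budgets for a log-concave measure and for a change of that measure. Our Lemma 11 is a Lagrangian form of his inequality, proved here from Prékopa's theorem, and we found Lemma 8 by linearizing it. His paper does not treat sparsification or transport potentials. Sudakov-type minoration for log-concave vectors is a separate line of work (see [BMM26]), which we do not use.

**Entropic Transport.** Nutz and Wiesel [NW22] proved convergence of entropic potentials without a rate. For a fixed finite target, Altschuler, Niles-Weed, and Stromme [ANS22] and Delalande [Del22] give bounds as $\tau\to0$ whose constants depend on the target and on the source density. Delalande also differentiates the potentials in $\tau$ and uses the Prékopa–Leindler inequality, there to bound the Hessian of the dual problem. Lemma 8 needs no such bound, which is why it is dimension-free.

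**Other Ingredients.** Following a softmax along a path with evolving shifts, and exploiting the log-concavity of its soft active regions, are ideas from [Nad26]. Our thinning step is a truncated Gumbel-max construction, a discrete case of the Poisson functional representation of Li and El Gamal [LE18].

## 2 Preliminaries

### 2.1 Log-Concave Measures

We use two classical facts.

- **Prékopa's theorem** [Pré73]. If $\mu$ is log-concave and $U(x,y)$ is jointly convex, then $y\mapsto\log\int e^{-U(x,y)}d\mu(x)$ is concave. Linear images and convolutions of log-concave measures are log-concave.
- **Borell's lemma** [Bor74]. If $X$ is log-concave and $q$ is a seminorm, then $\|q(X)\|_{L^p}\le Cp\,\mathbb Eq(X)$ for $p\ge1$. If $\Pr[q(X)\le1]\ge2/3$, then $\mathbb Eq(X)\le C$.

Three more results are needed only in Section 4.

- **The Brascamp–Lieb inequality** [BL76]. If $d\nu\propto e^{-U}dx$ with $U\in C^2$ and $\nabla^2U\succ0$, then $\operatorname{Var}_\nu[g]\le\int\nabla g^\top(\nabla^2U)^{-1}\nabla g\,d\nu$ for $g\in C^1\cap L^2(\nu)$.
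- **Small balls** [Lat99]. If $X$ is log-concave and not identically zero, and $q$ is a norm, then $\Pr[q(X)\le\eta\,\mathbb Eq(X)]\le C\eta$ for $\eta>0$.
- **Thin shell** [GM11]. If $Y\in\mathbb R^d$ is centered and log-concave with identity covariance, then $\mathbb E(\|Y\|_2/\sqrt d-1)^2\le Cd^{-1/3}$.

### 2.2 Reduction to a Finite Index Set

Absorbing $t\cdot\mathbb EX$ into $m_t$, we may assume that $X$ is centered. If $w_X(T)=0$, all the variables $X\cdot t$ agree almost surely, and one index suffices.

Otherwise, since $\{(t,m_t):t\in T\}$ is separable, $f$ is an increasing limit of maxima over finite subsets of $T$. The convergence holds in $L^2$ by domination, and passing to a subset does not increase the width. After halving $\varepsilon$ and $\delta$, we may therefore assume that $T$ is finite.

Next we restrict to the linear span of the support of $X$. Among indices with the same projection to this span, we keep one with the largest drift. Ties now have probability zero. Finally we delete the indices that attain the maximum with probability zero.

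Thus, through the end of Section 3, we assume the following.

- The law $\mu$ of $X$ is centered and log-concave, and has a density.
- The set $T$ is finite, and $w>0$ is an upper bound for its width.
- Every index attains the maximum defining $f$ with positive probability.

We write $L_0(x)$ for the maximizing index. The law of $L_0$ under a measure $\nu$ is called the *winning law* under $\nu$.

### 2.3 Softmax and Balanced Shifts

For $a\in\mathbb R^T$ and $\tau>0$, define
$$
F_{a,\tau}(x):=\tau\log\sum_{t\in T}e^{(x\cdot t+a_t)/\tau},\qquad
\omega_t^{a,\tau}(x):=e^{(x\cdot t+a_t-F_{a,\tau}(x))/\tau},
$$
and let $F_{a,0}(x):=\max_t\{x\cdot t+a_t\}$. The weights $\omega_t$ sum to one, and $0\le F_{a,\tau}-F_{a,0}\le\tau\log|T|$. As the perspective of a log-sum-exp function, $F_{a,\tau}(x)$ is jointly convex in $(x,a,\tau)$. Prékopa's theorem therefore gives, for each $t\in T$ and each fixed $\bar\tau>0$,
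$$
(a,\tau)\longmapsto\log\int\big(\omega_t^{a,\tau}\big)^{\tau/\bar\tau}d\mu\quad\text{is concave.}\tag{1}
$$

Call a probability measure $\nu$ *admissible* if $d\nu/d\mu$ is bounded above and below by positive constants, and put $D(\nu):=\mathrm{KL}(\nu\|\mu)$. A triple $(\nu,a,\tau)$ defines random variables
$$
X\sim\nu,\qquad \Pr[L=t\mid X]=\omega_t(X),\qquad \ell:=\log\omega_L(X).
$$
They satisfy
$$
X\cdot L=\tau\ell+F_{a,\tau}(X)-a_L.\tag{2}
$$
For $b\in\mathbb R^T$ and $\xi:=b_L-\ell$, direct differentiation gives
$$
\frac{d}{ds}\Big|_{s=0}F_{a+sb,\tau+s}(X)=\mathbb E[\xi\mid X],\qquad
\frac{d^2}{ds^2}\Big|_{s=0}F_{a+sb,\tau+s}(X)=\frac{\operatorname{Var}[\xi\mid X]}\tau.\tag{3}
$$
All integrands that we differentiate, and their derivatives, grow polynomially in $x$, locally uniformly in $a$ and $\tau>0$. Differentiation under the integral is therefore justified.

Fix a probability vector $\sigma$ on $T$ with positive entries and Shannon entropy $H(\sigma)$. We call $a$ *balanced* for $(\nu,\sigma,\tau)$ if $L\sim\sigma$. In that case the mutual information between $X$ and $L$ is
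$$
I_\nu(\tau):=\mathbb E\ell+H(\sigma)\in[0,H(\sigma)].
$$
We also define
$$
J_\nu(a,\tau):=\int F_{a,\tau}\,d\nu-\sigma\cdot a-\tau H(\sigma),\qquad V_\nu(\tau):=\min_aJ_\nu(a,\tau).
$$

**Lemma 6.** *Let $\nu$ be admissible.*

1. *For $\tau>0$, the balanced vectors are exactly the minimizers of $J_\nu(\cdot,\tau)$. They exist and are unique up to adding a constant. The one with $\sum_ta_t=0$ is smooth in $\tau$.*
2. *The function $V_\nu$ is continuous on $[0,\infty)$, and $V_\nu(0)-V_\nu(\tau)=\int_0^\tau I_\nu(s)\,ds$.*
3. *If $\sigma$ is the winning law under $\nu$, then $V_\nu(0)=J_\nu(m,0)=\mathbb E_\nu[X\cdot L_0(X)]$. For every minimizer $a$ of $J_\nu(\cdot,0)$, the function $F_{a,0}-f$ is constant on the support of $\mu$.*

*Proof.* The function $J_\nu$ is convex in $a$ and is unchanged when a constant is added to $a$. By Jensen's inequality, for $\tau\ge0$,
$$
J_\nu(a,\tau)\ge\big(\min_t\sigma_t\big)\big(\max_ta_t-\min_ta_t\big)-\max_t|t\cdot\mathbb E_\nu X|-\tau H(\sigma).\tag{4}
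$$
Hence minimizers exist. For $\tau>0$, the gradient in $a$ is $(\int\omega_t\,d\nu-\sigma_t)_t$. The Hessian is the form $b\mapsto\mathbb E\operatorname{Var}[b_L\mid X]/\tau$, which is positive definite modulo constants. The implicit function theorem completes part 1.

The uniform bound on $F_{a,\tau}-F_{a,0}$ gives continuity of $V_\nu$ at $0$. For $\tau>0$, equation (3) and stationarity in $a$ give $V_\nu'(\tau)=-\mathbb E\ell-H(\sigma)=-I_\nu(\tau)$. This proves part 2.

For part 3, we have $J_\nu(a,0)=\mathbb E_\nu[F_{a,0}(X)-a_{L_0(X)}]\ge\mathbb E_\nu[X\cdot L_0(X)]$, with equality at $a=m$. Equality forces $L_0(x)$ to attain $F_{a,0}(x)$ for $\mu$-almost every $x$. Then $\nabla F_{a,0}=\nabla f$ almost everywhere on the support of $\mu$, which is convex. So the difference is constant there. ∎

**Lemma 7.** *Let $a$ be balanced for $(\mu,\sigma,\tau)$, and put $W(\tau):=\mathbb E[X\cdot L]$. Then*
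$$
a_t\le\mathbb EF_{a,\tau}(X)+\tau\log\sigma_t,\qqu 0\le\tau I_\mu(\tau)\le W(\tau)\le w,\qquad\int_0^\tau I_\mu(s)\,ds\le w.
$$
*Moreover, $W(\tau)\to V_\mu(0)$ as $\tau\to0$.*

*Proof.* Since $\mu$ is centered, Jensen's inequality gives $\log\sigma_t=\log\int\omega_t\,d\mu\ge(a_t-\mathbb EF_{a,\tau})/\tau$. Averaging over $t\sim\sigma$ gives $V_\mu(\tau)\ge0$. By (2), $V_\mu(\tau)=W(\tau)-\tau I_\mu(\tau)$. Also $W(\tau)\le\mathbb E\max_tX\cdot t\le w$ and $V_\mu(0)\le J_\mu(0,0)\le w$. The claims now follow from Lemma 6(2) and $I_\mu\le H(\sigma)$. ∎

## 3 Sparsification of Log-Concave Processes

### 3.1 The Principal Technical Lemma

Let $\rho$ be the winning law under $\mu$. Let $a(\tau)$ be the vector balanced for $(\mu,\rho,\tau)$ with $\sum_ta_t(\tau)=0$, and put $\varphi_\tau:=F_{a(\tau),\tau}$. A dot denotes the derivative in $\tau$.

**Lemma 8.** *For every $\tau>0$, we have $\operatorname{Var}_\mu[\dot\varphi_\tau]\le-W'(\tau)$.*

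*Proof.* Fix $\tau$, and let $(X,L)$ be the pair defined by $(\mu,a(\tau),\tau)$.

**Step 1: Computing $W'$.** Put $\zeta:=\dot a_L-\ell-\dot\varphi_\tau(X)$. The derivative of $\log\omega_t(x)$ along the path, evaluated at $(X,L)$, is $\zeta/\tau$. Differentiating the identities $\sum_t\omega_t(x)=1$ and $\int\omega_t\,d\mu=\rho_t$ gives
$$
\mathbb E[\zeta\mid X]=0,\qquad\mathbb E[\zeta\mid L]=0.\tag{5}
$$
So $\zeta$ is orthogonal to functions of $X$ alone and to functions of $L$ alone. By (2),
$$
W'(\tau)=\frac{\mathbb E[(X\cdot L)\,\zeta]}\tau=\mathbb E[\ell\,\zeta]=-\mathbb E[\zeta^2].\tag{6}
$$

**Step 2: Applying Prékopa's theorem.** Fix $b\in\mathbb R^T$ and let $\xi:=b_L-\ell$. By (1) with $\bar\tau=\tau$, the function
$$
\Lambda_t(s):=\log\int\exp\Big(\frac{x\cdot t+a_t+sb_t-F_{a+sb,\tau+s}(x)}\tau\Big)d\mu(x)
$$
is concave for $s>-\tau$. At $s=0$, the normalized integrand is the law of $X$ given $L=t$. By (3),
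$$
0\ge\tau^2\Lambda_t''(0)=\operatorname{Var}\big[\mathbb E[\xi\mid X]\bigm|L=t\big]-\mathbb E\big[\operatorname{Var}[\xi\mid X]\bigm|L=t\big].
$$
Averaging over $t\sim\rho$ gives
$$
\mathbb E\operatorname{Var}\big[\mathbb E[\xi\mid X]\bigm|L\big]\le\mathbb E\operatorname{Var}[\xi\mid X].\tag{7}
$$

**Step 3: Choosing the direction.** The choice $b=\dot a$ controls only the variance of $\dot\varphi_\tau(X)$ given $L$. We add a correction that recovers the full variance.

Let $G:=\dot\varphi_\tau(X)-\mathbb E\dot\varphi_\tau(X)$. Define an operator on $\mathbb R^T$ by
$$
(Qu)_t:=\mathbb E\big[\mathbb E[u_L\mid X]\bigm|L=t\big].
$$
Its matrix $Q_{ts}=\rho_t^{-1}\int\omega_t\omega_s\,d\mu$ is stochastic, has positive entries, and is self-adjoint in $L^2(\rho)$. Hence the range of $\mathrm{Id}-Q$ is the space of vectors with $\rho$-mean zero. Choose $u$ with $(u-Qu)_t=\mathbb E[G\mid L=t]$, and put $Z:=u_L-\mathbb E[u_L\mid X]$. Then
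$$
\mathbb E[Z\mid X]=0,\qquad\mathbb E[G-Z\mid L]=0.
$$

Now take $b=\dot a+u$, so that $\xi=\zeta+\dot\varphi_\tau(X)+u_L$. The variable $\mathbb E[\xi\mid X]$ differs from $G-Z$ by a function of $L$. The left side of (7) is therefore
$$
\mathbb E[(G-Z)^2]=\mathbb E[G^2]+\mathbb E[Z^2].
$$
Also $\xi-\mathbb E[\xi\mid X]=\zeta+Z$, so by (5) the right side of (7) is $\mathbb E[\zeta^2]+\mathbb E[Z^2]$. Cancelling $\mathbb E[Z^2]$ and using (6) proves the lemma. ∎

**Corollary 9.** *With $W(0):=\mathbb E[X\cdot L_0(X)]$, we have*
$$
\operatorname{Var}_\mu[\varphi_\tau-f]\le\tau\,(W(0)-W(\tau))\le\tau w.
$$

*Proof.* For $0<\tau_0<\tau$, the Minkowski and Cauchy–Schwarz inequalities give
$$
\operatorname{Var}_\mu[\varphi_\tau-\varphi_{\tau_0}]^{1/2}\le\int_{\tau_0}^\tau\sqrt{-W'(s)}\,ds\le\sqrt{\tau\,(W(\tau_0)-W(\tau))}.
$$
Let $\tau_0\to0$. By Lemmas 6(3) and 7, $W(\tau_0)\to W(0)$. By (4), the vectors $a(\tau_0)$ stay bounded, and any limit point $a^*$ minimizes $J_\mu(\cdot,0)$. Along a subsequence, $\varphi_{\tau_0}$ converges uniformly to $F_{a^*,0}$. By Lemma 6(3), this function equals $f$ plus a constant on the support of $\mu$. ∎

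### 3.2 Comparing Two Temperatures

We record two inequalities that will each be used twice. Let $\omega^0$ and $\omega^1$ be softmax weights at temperatures $\tau_0<\tau_1$, with arbitrary shifts, and put $\kappa:=(\tau_1-\tau_0)/(\tau_1+\tau_0)$. For every positive probability vector $\sigma$,
$$
\sum_t\sigma_t\log\int(\omega_t^0)^{1-\kappa}d\mu+\sum_t\sigma_t\log\int(\omega_t^1)^{1+\kappa}d\mu\le-2H(\sigma).\tag{8}
$$
To see this, let $\bar\omega$ be the weights for the averaged shifts and the temperature $\bar\tau=(\tau_0+\tau_1)/2$. By (1), the left side is at most $2\sum_t\sigma_t\log\int\bar\omega_t\,d\mu$. This is at most $-2H(\sigma)$, because the numbers $\int\bar\omega_t\,d\mu$ form a probability vector.

Next, suppose that $\omega$ comes from shifts balanced for $(\nu,\sigma,\tau)$, with $\nu$ admissible. For $|\theta|<1$,
$$
\sum_t\sigma_t\log\int\omega_t^{1+\theta}d\mu\ \ge\ -(1+\theta)H(\sigma)+\theta I_\nu(\tau)-D(\nu).\tag{9}
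$$
Indeed, $\int\omega_t^{1+\theta}d\mu=\sigma_t\,\mathbb E\big[e^{\theta\ell}\frac{d\mu}{d\nu}(X)\bigm|L=t\big]$. Apply Jensen's inequality to the logarithm and average over $t$.

**Lemma 10.** *Let $a\in\mathbb R^T$ and $\tau>0$ be arbitrary. Put $p_t:=\int\omega_t\,d\mu$ and $r_t:=\omega_t/p_t$. Then*
$$
\sum_tp_t\int r_t^{5/4}d\mu\ \le\ \sum_t\|\omega_t\|_{L^{4/3}(\mu)}\ \le\ e^{w/(2\tau)}.
$$

*Proof.* Jensen's inequality for the probability measure $r_t\,d\mu$ gives $\int r_t^{5/4}d\mu\le(\int r_t^{4/3}d\mu)^{3/4}$. This is the first inequality.

Let $A$ be the middle sum and put $\sigma_t:=\|\omega_t\|_{L^{4/3}}/A$. Apply (8) with $\omega^1=\omega$ and with $\omega^0$ balanced for $(\mu,\sigma,\tau/2)$, so that $\kappa=1/3$. Bounding the first sum in (8) by (9), we get
$$
-\tfrac23H(\sigma)-\tfrac13I_\mu(\tau/2)+\tfrac43\big(\log A-H(\sigma)\big)\le-2H(\sigma).
$$
Thus $\log A\le I_\mu(\tau/2)/4$, which is at most $w/(2\tau)$ by Lemma 7. ∎

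The next lemma is the form of Zhang's comparison [Zha26] that we need for Theorem 2.

**Lemma 11.** *Fix $\sigma$ and $\tau$, and put $\Gamma_\nu:=V_\nu(0)-V_\nu(\tau)$. For admissible $\nu,\nu'$ and $0<\eta\le1$,*
$$
\Gamma_{\nu'}\le(1+\eta)\Gamma_\nu+\frac{3\tau}\eta\big(D(\nu)+D(\nu')\big).
$$

*Proof.* For $s>0$, apply (8) to the weights balanced for $(\nu,\sigma,s/(1+\eta))$ and for $(\nu',\sigma,s)$. Here $\kappa=\eta/(2+\eta)\ge\eta/3$. Bounding both sums by (9) gives
$$
I_{\nu'}(s)\le I_\nu\Big(\frac s{1+\eta}\Big)+\frac3\eta\big(D(\nu)+D(\nu')\big).
$$
Integrate over $s\in(0,\tau)$, using Lemma 6(2) and $I_\nu\ge0$. ∎

### 3.3 From a Softmax to a Sparse Maximum

**Lemma 12.** *Let $F=F_{a,\tau}$ with $\tau>0$, and let $N\ge1$. There is a random sparsifier $h$, independent of $X\sim\mu$ and of expected size at most $N+1$, with the following properties. Probabilities and expectations are over both $h$ and $X$.*

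1. *For every $y>0$,*
$$
\Pr\big[\,|h(X)-f(X)|>|F(X)-f(X)|+\tau y\,\big]\le2e^{-y}+N^{-1/4}e^{w/(2\tau)}.
$$
2. *If $\mathbb EF(X)=\mathbb Ef(X)$, then*
$$
\big(\mathbb E|h(X)-f(X)|^2\big)^{1/2}\le\|F-f\|_{L^2(\mu)}+\sqrt2\,\tau+Cw\,N^{-1/16}e^{w/(4\tau)}.
$$

*Proof.* Use the notation $p_t,r_t$ of Lemma 10, and let $t_0$ be an index with the largest drift. Draw independent exponential variables $(Y_t)_{t\in T}$ of mean one. Define $h$ by
$$
S:=\{t:Y_t\le Np_t\}\cup\{t_0\},\qquad c_s:=\max\{0,\ a_s-\tau\log Y_s-m_s\}.
$$
Then $\mathbb E|S|\le1+\sum_tNp_t=N+1$.

Consider the maximum over all perturbed indices,
$$
\widetilde F(X):=\max_{t\in T}\{X\cdot t+a_t-\tau\log Y_t\}=F(X)-\tau\log M,\qquad M:=\min_t\frac{Y_t}{\omega_t(X)},
$$
and let $L$ be the index attaining it. Given $X$, the variables $Y_t/\omega_t(X)$ are independent exponentials whose rates sum to one. So $\Pr[L=t\mid X]=\omega_t(X)$, and $M$ is a mean-one exponential variable independent of $(X,L)$.

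Let $B$ be the event $Y_L>Np_L$. Since $Y_L=M\omega_L(X)$,
$$
\Pr[B\mid X,L]=e^{-N/r_L(X)}\le\big(r_L(X)/N\big)^\alpha\qquad(0<\alpha\le1).\tag{10}
$$
With $\alpha=1/4$, Lemma 10 gives $\Pr[B]\le N^{-1/4}e^{w/(2\tau)}$.

We always have $h\le\max\{\widetilde F,f\}$. Outside $B$ we have $L\in S$, so $h(X)\ge\widetilde F(X)$. Hence, outside $B$,
$$
|h(X)-f(X)|\le|\widetilde F(X)-f(X)|\le|F(X)-f(X)|+\tau|\log M|.
$$
Since $\Pr[|\log M|>y]\le2e^{-y}$, part 1 follows.

For part 2, note that $a$ is balanced for $(\mu,p,\tau)$. On $B$ we have $Y_L\ge p_L$, so Lemma 7 gives
$$
a_L-\tau\log Y_L\le\mathbb EF(X)=\mathbb Ef(X)\le m_{t_0}+w.
$$
Also $h(X)\ge X\cdot t_0+m_{t_0}$. Thus on $B$ we have $h(X)\ge\widetilde F(X)-R_L(X)$, where $R_t(x):=|x\cdot(t-t_0)|+w$. In all cases,
$$
|h(X)-f(X)|\le|F(X)-f(X)|+\tau|\log M|+R_L(X)\mathbf 1_B.
$$

It remains to bound the last two terms in $L^2$. We have $\mathbb E[\log^2M]<2$. Since $X$ is centered,
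$$
\mathbb E|X\cdot(t-t_0)|=2\,\mathbb E\max\{X\cdot t,X\cdot t_0\}\le2w,
$$
so $\|R_t\|_{L^{20}(\mu)}\le Cw$ by Borell's lemma. Using (10) with $\alpha=1/8$, Hölder's inequality, and Lemma 10,
$$
\begin{aligned}
\mathbb E[R_L(X)^2\mathbf 1_B]&\le N^{-1/8}\sum_tp_t\int r_t^{9/8}R_t^2\,d\mu\\
&\le N^{-1/8}\Big(\sum_tp_t\int r_t^{5/4}d\mu\Big)^{9/10}\Big(\sum_tp_t\int R_t^{20}d\mu\Big)^{1/10}
\le Cw^2N^{-1/8}e^{w/(2\tau)}.
\end{aligned}
$$
The triangle inequality gives part 2. ∎

### 3.4 Proof of Theorem 1

Let $\eta:=c\varepsilon$ for a small constant $c$, and set $\tau:=\eta^2w$ and $N:=\exp(20/\eta^2)$. Add a constant to $a(\tau)$ so that the corresponding softmax $F$ has the same mean as $f$. By Corollary 9, $\|F-f\|_{L^2(\mu)}\le\eta w$. Lemma 12(2) gives
$$
\big(\mathbb E|h(X)-f(X)|^2\big)^{1/2}\le\big(\eta+\sqrt2\,\eta^2+Ce^{-1/\eta^2}\big)w\le\varepsilon w/2.
$$
By Markov's inequality, the random sparsifier has $L^2(\mu)$ error above $\varepsilon w$ with probability at most $1/4$. Its size exceeds $3(N+1)$ with probability at most $1/3$. Some outcome satisfies both bounds. ∎

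### 3.5 Proof of Theorem 2

We replace Corollary 9 by a tail bound for a different choice of shifts.

**Lemma 13.** *For every $\tau>0$ and $0<u\le w$, there is $a\in\mathbb R^T$ with*
$$
\Pr\big[\,|f(X)-F_{a,\tau}(X)|>2u\,\big]\le2\exp\Big(-\frac{u^2}{192\,\tau w}\Big).
$$

*Proof.* Put $\lambda:=u/(96\tau w)$ and $\chi(y):=2u\tanh(y/(2u))$. The function $\chi$ is odd, bounded, and strictly increasing, and $y-\chi(y)$ is nondecreasing.

**Step 1: A fixed point.** For $a\in\mathbb R^T$, let $\Delta_a:=f-F_{a,\tau}$, which is a bounded function. Define probability measures
$$
d\nu_\pm^a\propto e^{\pm\lambda\chi(\Delta_a)}\,d\mu,
$$
and let $\sigma^a$ be the winning law under $\nu_+^a$. Let $\Theta(a)$ be the vector balanced for $(\nu_-^a,\sigma^a,\tau)$, with its additive constant determined by $\int\chi(\Delta_{\Theta(a)})\,d\mu=0$.

The densities of $\nu_\pm^a$ with respect to $\mu$ lie in $[e^{-4\lambda u},e^{4\lambda u}]$. So the entries of $\sigma^a$ are bounded below, and the first moments of $\nu_-^a$ are bounded, uniformly in $a$. Comparing (4) with the value of $J$ at the zero vector bounds the differences between entries of $\Theta(a)$. The normalization then bounds the entries themselves.

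The equations defining $\Theta(a)$ are continuous in $a$ and in the unknown, and they have a unique solution. Hence $\Theta$ is continuous with bounded range, and Brouwer's theorem gives a fixed point $a$. We now drop $a$ from the notation and write $F=F_{a,\tau}$.

**Step 2: Bounding the mean gap.** Let $A:=\int\Delta\,d\nu_+-\int\Delta\,d\nu_-$ and $D:=D(\nu_+)+D(\nu_-)$. By Lemma 6,
$$
V_{\nu_+}(0)=J_{\nu_+}(m,0),\qquad V_{\nu_-}(\tau)=J_{\nu_-}(a,\tau).
$$
By the definition of $V$ as a minimum,
$$
V_{\nu_-}(0)\le J_{\nu_-}(m,0),\qquad V_{\nu_+}(\tau)\le J_{\nu_+}(a,\tau).
$$
These four relations give $A\le\Gamma_{\nu_+}-\Gamma_{\nu_-}$.

Lemma 7 gives $\Gamma_\mu\le w$. So Lemma 11 with $\eta=1$ gives $\Gamma_{\nu_-}\le2w+3\tau D$. Applying Lemma 11 to $\nu_-$ and $\nu_+$, with $\eta:=12\tau\lambda=u/(8w)$, we obtain
$$
A\le\eta\,\Gamma_{\nu_-}+\frac{3\tau D}\eta\le2\eta w+\frac{6\tau D}\eta=\frac u4+\frac D{2\lambda}.\tag{11}
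$$

**Step 3: Exponential moments.** Let $K_\pm:=\log\int e^{\pm\lambda\chi(\Delta)}d\mu$. Both are nonnegative, because $\int\chi(\Delta)\,d\mu=0$. From the definition of $\nu_\pm$,
$$
D+K_++K_-=\lambda\int\chi(\Delta)\,d(\nu_+-\nu_-)\le\lambda A.
$$
The inequality holds because $\Delta-\chi(\Delta)$ and $d\nu_+/d\nu_-$ are both nondecreasing functions of $\Delta$, and so have nonnegative covariance under $\nu_-$.

In particular $D\le\lambda A$, and (11) gives $A\le u/2$. Hence $K_\pm\le\lambda u/2$. If $|\Delta|>2u$ then $|\chi(\Delta)|>u$, and by Markov's inequality this has probability at most $2e^{-\lambda u/2}$. ∎

*Proof of Theorem 2.* Set $\tau:=\varepsilon^2w/(C_1\log(1/\delta))$ and $N:=e^{6w/\tau}$. Apply Lemma 13 with $u=\varepsilon w/4$, and then Lemma 12(1) with $y=\varepsilon w/(2\tau)$. The probability, over $h$ and $X$, of an error above $\varepsilon w$ is at most
$$
2e^{-\varepsilon^2w/(3072\tau)}+2e^{-\varepsilon w/(2\tau)}+e^{-w/\tau}.
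$$
This is at most $\delta/4$ when $C_1$ is large. By Markov's inequality, some outcome of $h$ has failure probability at most $\delta$ and size at most $3(N+1)$. ∎

## 4 Applications

### 4.1 Convergence of Entropic Potentials

The dimension-dependent bound in Theorem 3 needs one more estimate.

**Lemma 14.** *In the setting of Lemma 8, $-W'(\tau)\le n$.*

*Proof.* By (5), we have $\mathbb E[\zeta^2]=-\mathbb E[\zeta\,(\ell-\mathbb E[\ell\mid L])]$. So (6) and Cauchy–Schwarz give $-W'(\tau)\le\mathbb E\operatorname{Var}[\ell\mid L]$. We show that the right side is at most $n$ for arbitrary fixed shifts.

The weights depend only on the projection of $x$ onto $\operatorname{span}(T-T)$. Replacing $\mu$ by its marginal, we may assume that this span is $\mathbb R^n$. The quantity $\mathbb E\operatorname{Var}[\ell\mid L]$ is a continuous function of the integrals of the bounded continuous functions $\omega_t\log^j\omega_t$, for $j=0,1,2$. Convolving with a small Gaussian and passing to the limit, we may also assume that $\mu$ has a smooth positive density.

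Let $\bar t(x)$ and $\Sigma(x)\succ0$ be the mean and covariance of $L$ given $X=x$. Then
$$
\nabla\log\omega_t=(t-\bar t)/\tau,\qquad-\nabla^2\log\omega_t=\Sigma/\tau^2.
$$
So the potential of the law of $X$ given $L=t$ has Hessian at least $\Sigma/\tau^2$. By the Brascamp–Lieb inequality,
$$
\mathbb E\operatorname{Var}[\ell\mid L]\le\mathbb E\big[(L-\bar t(X))^\top\Sigma(X)^{-1}(L-\bar t(X))\big]=n.\qquad∎
$$

*Proof of Theorem 3.* First let $\rho$ have finite support $T$. The Brenier potential then has the form $f=\max_t\{x\cdot t+m_t\}$, with winning law $\rho$. The law of the balanced pair $(X,L)$ has the correct marginals and a density of the stated exponential form, so it is $\pi_\tau$. Corollary 9 gives the first inequality. Lemma 7 gives $W(\tau)\ge0$, and Lemma 14 gives $W(0)-W(\tau)\le n\tau$.

Now let both measures be supported in a ball of radius $R$. Take finitely supported measures $\rho_k$ in this ball converging weakly to $\rho$. For each fixed $\tau\ge0$, both potentials for $(\mu,\rho_k)$ have $R$-Lipschitz extensions, given by their optimality equations. After normalization, a subsequence converges uniformly on the ball to a pair of optimal potentials for $(\mu,\rho)$, and the values $W(\tau)$ converge. The potential $\varphi_\tau$ is unique on the support of $\mu$ up to a constant. For $\tau=0$, this uses that $\mu$ has a density and convex support. The inequalities therefore pass to the limit. ∎

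### 4.2 A Junta Theorem for Norms

As in [DNOS26, Nad26], we replace the constant shifts by a concentrated seminorm.

*Proof of Theorem 4.* Restricting to the span of $X$ and changing coordinates, we may assume that $X$ has identity covariance. Let $T$ be the dual unit ball of $q$, so that $w:=w_X(T)=\mathbb Eq(X)$. Put $\alpha:=c\varepsilon^2$.

By the thin-shell bound, there is $d=\operatorname{poly}(1/\varepsilon)$ such that, if $n\ge d$, the seminorm $z(x):=\|(x_1,\dots,x_d)\|_2/\sqrt d$ satisfies $\Pr[|z(X)-1|>\alpha]\le\varepsilon/4$. If $n<d$, we take $\phi=q$.

Apply Theorem 2 with accuracy $\alpha$ and failure probability $\varepsilon/8$. This gives $h(x)=\max_{s\in S}\{x\cdot s+c_s\}$ with $|S|\le\exp(O(\log(1/\varepsilon)/\varepsilon^4))$. The variable $q(X)-X\cdot s$ is nonnegative with mean $w$, so it is at most $2w$ with probability at least $1/2$. That event meets the event $|h(X)-q(X)|\le\alpha w$. Hence $c_s\le3w$ for every $s\in S$.

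Define
$$
\phi(x):=\max_{s\in S}\{|x\cdot s|+c_s\,z(x)\}.
$$
This is an $(|S|+d)$-junta norm. It differs from $\max\{h(x),h(-x)\}$ by at most $3w|z(x)-1|$. Since $X$ is symmetric, $|\phi(X)-q(X)|\le4\alpha w$ with probability at least $1-\varepsilon/2$.

By the small-ball bound, $q(X)\ge c_0\varepsilon w$ with probability at least $1-\varepsilon/2$, for a universal $c_0>0$. Taking $c\le c_0/4$ completes the proof. ∎

### 4.3 Polyhedral Approximation

*Proof of Corollary 5.* Let $q$ be the norm with unit ball $K$, and let $T$ be its dual unit ball. By Borell's lemma, $w_X(T)=\mathbb Eq(X-\mathbb EX)\le2\,\mathbb Eq(X)\le C$. Theorem 2 gives a sparsifier $h$ of the stated size with $|h-q|\le\varepsilon$ outside a set of measure $\delta$. Take $P:=\{h\le1\}$. The two sets in the statement are disjoint, and both lie in the exceptional set. ∎

## 5 Lower Bounds

Both results in this section allow arbitrary real shifts.

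### 5.1 Dependence on the Failure Probability

We adapt the ray argument of [Nad26, Section 5.1].

**Proposition 15.** *Let $\varepsilon,\delta>0$ be sufficiently small, and put $d:=\lfloor c\log(1/\delta)/\varepsilon^2\rfloor$. Let $X\sim N(0,I_d)$, $T=d^{-1/2}\,\mathbb S^{d-1}$, and $m\equiv0$. Every $h$ satisfying the error bound of Theorem 2 has size greater than $\frac12e^{d/8}$.*

*Proof.* Write $X=\sqrt d\,r\theta$, where $\theta$ is uniform on the sphere and independent of $r\ge0$. Then $f(X)=r$ and $w_X(T)\le1$.

Suppose that $|S|\le\frac12e^{d/8}$. For a unit vector $v$, the cap $\{\theta\cdot v>1/2\}$ has measure at most $e^{-d/8}$. So for at least half of the directions $\theta$, every affine piece of $r\mapsto h(\sqrt d\,r\theta)$ has slope at most $1/2$. For such $\theta$, the radii at which $|f-h|\le\varepsilon$ lie in an interval of length $4\varepsilon$. This interval misses either $[0,1]$ or $(1+4\varepsilon,\infty)$.

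By the standard lower bound on chi-squared tails, each of these two sets of radii has probability at least $c_1e^{-Cd\varepsilon^2}$, for a universal $c_1>0$. The failure probability is therefore at least $\frac12c_1e^{-Cd\varepsilon^2}$. This exceeds $\delta$ when $c$ and $\delta$ are small. ∎

### 5.2 Beyond Log-Concavity

**Proposition 16.** *Let $R>0$ be a nonconstant random variable with finite variance. Let $X=RG$, where $G\sim N(0,I_n)$ is independent of $R$, and let $T=n^{-1/2}\,\mathbb S^{n-1}$ and $m\equiv0$. There is $c_R>0$ such that, for large $n$, every $h$ with $\|f(X)-h(X)\|_{L^2}\le c_R\,w_X(T)$ has size at least $e^{c_Rn}$.*

*Proof.* We have $\|f(X)-R\|_{L^2}\to0$, so $w_X(T)\to\mathbb ER$. The function $h(X)$ differs from the constant $\max_sc_s$ by at most $\max_{s\in S}|X\cdot s|$. The $L^2$ norm of this maximum is at most $C\|R\|_{L^2}\sqrt{\log(2|S|)/n}$. Hence
$$
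\|f(X)-h(X)\|_{L^2}\ge\sqrt{\operatorname{Var}[R]}-C\|R\|_{L^2}\sqrt{\log(2|S|)/n}-o(1),
$$
and the claim follows. ∎

If $R$ is uniform on $\{1,2\}$, then $X$ is subgaussian, and $w_X(T)$ is exactly $3/2$ times the Gaussian width for every $T$. So information about expected suprema alone cannot imply sparsification.

If $R=\sqrt{k/\chi_k^2}$ with $k\ge3$, then $X$ has density proportional to $(1+\|x\|_2^2/k)^{-(n+k)/2}$. Its law is $(-1/k)$-concave in the sense of [Bor74]. So for every $s<0$, dimension-free sparsification fails for the class of $s$-concave measures, while Theorem 1 establishes it at $s=0$.
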